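\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\norm}[1]{\left\|#1\right\|}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathring{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\les}{\lesssim}

\title{\bf Non-conservative $H^{1/2-}$ weak solutions of the 3D Euler equations from piecewise constant shear flows}
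\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the theorem of Buckmaster, Masmoudi, Novack, and Vicol that the 3D incompressible Euler equations have non-conservative weak solutions in $C^0_tH^\beta_x$ for every $\beta<1/2$. The approximate solutions are constant on finitely many space-time polytopes, and each step removes the Reynolds stress exactly, except in a thin layer along the faces. The resulting solution belongs to $C^0_tW^{s,r}_x$ for all $1\le r<\infty$ and $0<s<1/r$ simultaneously. In particular, the argument also proves the intermittent Onsager theorem of Novack and Vicol.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the Euler equations of an ideal incompressible fluid,
\begin{equation}\label{eq:Euler}
\partial_t v+\div(v\otimes v)+\nabla p=0,\qquad \div v=0,
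\end{equation}
on the periodic box $\T^3=[-\pi,\pi]^3$. A weak solution is a velocity $v\in L^2_tL^2_x$ which satisfies \eqref{eq:Euler} in the sense of distributions for some pressure $p$. Our purpose is to prove the following flexibility statement by elementary means.

\begin{theorem}[\textbf{Main result}]\label{thm:main}
Let $T>0$ and $\epsilon>0$, and let $v_{\rm start},v_{\rm end}\in L^2(\T^3)$ be divergence-free vector fields with equal means. Then \eqref{eq:Euler} has a weak solution $v$ which belongs to $C([0,T];H^\beta(\T^3))$ for every $\beta\in(0,1/2)$ and satisfies
\begin{equation}\label{eq:endpoints}
\norm{v(\cdot,0)-v_{\rm start}}_{L^2(\T^3)}\le\epsilon,\qquad
\norm{v(\cdot,T)-v_{\rm end}}_{L^2(\T^3)}\le\epsilon.
\end{equation}
More generally, $v\in C([0,T];W^{s,r}(\T^3))$ for all $1\le r<\infty$ and $0<s<1/r$.
\end{theorem}

For one fixed $\beta$, the first assertion is the main theorem of Buckmaster, Masmoudi, Novack, and Vicol \cite[Theorem~1.1]{BMNV}. If the two given fields have different $L^2$ norms and $\epsilon$ is small, then $v$ does not conserve kinetic energy.

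\begin{remark}[\textbf{Corollaries of the proof}]\
\begin{enumerate}[(a)]
\item The solution lies in $C^0_t(H^\beta\cap L^r)$ for all $\beta<1/2$ and $r<\infty$, and in $C^0_tW^{s,3}\subset C^0_tB^s_{3,\infty}$ for all $s<1/3$. Thus Theorem~\ref{thm:main} contains the intermittent Onsager theorem \cite[Theorem~1.1]{NV}.
\item The same iteration gives nonzero solutions of this regularity with compact support in time; see Remark~\ref{rem:compact}.
\end{enumerate}
We make no claim about prescribing the energy profile, or about the local energy inequality.
\end{remark}

\subsection{Context and motivation}

Onsager \cite{Onsager} predicted that one third of a derivative separates conservative from non-conservative Euler flows. Constantin, E, and Titi \cite{CET} proved that energy is conserved in $L^3_tB^s_{3,\infty}$ when $s>1/3$. On the flexible side, the examples of Scheffer \cite{Scheffer} and Shnirelman \cite{Shnirelman} were followed by the convex integration schemes of De Lellis and Sz\'ekelyhidi Jr., first for bounded solutions \cite{DLS09} and then for continuous ones \cite{DLS13}. The second of these, a Nash-type iteration, led to Isett's construction of non-conservative solutions in $C^s$ for every $s<1/3$ \cite{Isett}.

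The result of \cite{CET} leaves room for more than one third of a derivative in $L^2$, and measurements of turbulent flows do show such an excess, which is attributed to intermittency \cite{Frisch}. The first non-conservative solutions with this property uniformly in time were built in \cite{BMNV}. Novack and Vicol \cite{NV} added high integrability. Giri, Kwon, and Novack \cite{GKN1} then reorganized and simplified the scheme, and used their version to obtain the local energy inequality \cite{GKN2} and to prescribe the energy and a generalized helicity \cite{GKN3}. All the proofs of $C^0_tH^{1/2-}_x$ flexibility for \eqref{eq:Euler} that we know of belong to this family. They transport intermittent pipe flows along a rough velocity field, place the pipes so that they avoid each other, and propagate localized bounds on very many space and material derivatives. None of these steps is needed here.

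Our method is closer to convex integration for differential inclusions. We take from \cite{DLS09} the description of \eqref{eq:Euler} as a linear system with a pointwise constraint, and the localization of plane waves through a potential. Repeated replacement of a constant state by a laminate is the standard piecewise affine construction; see M\"uller and \v Sver\'ak \cite{MS}. Piecewise constant versions of it appear in the work of Faraco, Lindberg, and Sz\'ekelyhidi Jr.\ on magnetohydrodynamics \cite{FLS}, and piecewise polynomial potentials in that of Sorella and Tione \cite{ST}. The idea of extracting fractional Sobolev regularity from such a construction, by weighing the growth of interfaces against the decay of the unfinished volume, comes from R\"uland, Zillinger, and Zwicknagl \cite{RZZ1,RZZ2}, who used it in elasticity. Finally, we use a box spline, a classical object of approximation theory \cite{BHR}. What is added here is the observation that for the Euler equations this approach reaches the whole range $sr<1$, together with an exact localization that makes it work uniformly in time.

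\subsection{Ideas and difficulties}

Suppose that the velocity and the Reynolds stress are constant in some region. By Galilean invariance the velocity may be taken to be zero. After its smallest eigenvalue is moved into the pressure, the stress is nonnegative and has rank at most two. It is therefore the average of $V\otimes V$ for a \emph{single} shear flow $V$, made of flat layers which slide over one another. This flow solves \eqref{eq:Euler} exactly. Inserting it removes the whole stress, except where it is cut off at the boundary of the region. There is no transport error or Nash error, because the background is constant. The jumps between layers are acceptable, because indicator functions of polyhedra belong to $H^{1/2-}$.

Two points need care. First, the procedure can be repeated only if the fields are still piecewise constant after the cutoff. We achieve this by expanding the potential of $V$ in translates of one piecewise quadratic spline, and discarding the translates which do not fit in the region. Second, estimates at \emph{every} time require that no interface lie in a hyperplane $\{t={\rm const}\}$. We choose the spline so that all its interfaces move with finite speed.

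Classical vortex sheets conserve energy \cite{Shvydkoy}, as do all solutions in $L^\infty_{t,x}\cap L^1_tBV_x$ \cite{DRI}. There is no conflict with these results: our sheets accumulate, and the construction gives no bound in $BV$.

Section~\ref{sec:outline} explains the exponent $1/2$. In Section~\ref{sec:inductive} we state the inductive step and the base case, and deduce Theorem~\ref{thm:main}. Section~\ref{sec:blocks} introduces the potential, the spline, and the shear flow, which are used in Section~\ref{sec:proofs} to prove the two propositions. Appendix~\ref{sec:appendix} contains an elementary Sobolev estimate.

\section{Outline of the convex integration scheme}\label{sec:outline}

This section is heuristic and is not used in the proof. At stage $q$ the Reynolds stress vanishes outside a family of \emph{bad cells} of size $\ell_q$. At each time there are about $\ell_q^{-2}$ of them, so they fill a volume of about $\ell_q$.

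In each bad cell we insert a shear flow whose layers have thickness $\ell_{q+1}\ll\ell_q$. At a given time this divides the cell into about $(\ell_q/\ell_{q+1})^3$ smaller ones. Only those near the boundary remain bad, and there are about $(\ell_q/\ell_{q+1})^2$ of these. The number of bad cells therefore becomes about $\ell_{q+1}^{-2}$, and the count reproduces itself. The stress does not decrease pointwise; it tends to zero because its support shrinks.

The velocity increment $w_{q+1}$ lives on a set of volume $\ell_q$ and varies at scale $\ell_{q+1}$. Hence
\begin{equation}\label{eq:heuristic}
\norm{w_{q+1}}_{H^\beta}^2\approx \ell_q\,\ell_{q+1}^{-2\beta},\qquad \beta<1/2 .
\end{equation}
For $\ell_{q+1}=\ell_q^{\,b}$ this decays when $2\beta b<1$, which is also the restriction found in \cite{BMNV}. We have ignored the fact that amplitudes and interface speeds may grow by a fixed factor at each step. This multiplies \eqref{eq:heuristic} by $e^{O(q^2)}$, a loss which the choice $\ell_q\approx a^{-q^3}$ absorbs for all $\beta<1/2$ at once.

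\section{Inductive assumptions}\label{sec:inductive}

\subsection{General notations}

Points of $\R^4$ are written $z=(x,t)$, and $P_t=\{x:(x,t)\in P\}$ is the time slice of a set $P\subset\R^4$. The operators $\nabla$, $\div$, and $\Delta$ act in $x$. Matrices carry the Frobenius norm. Constants implicit in $\les$ are universal, apart from dependence indicated by subscripts. For $0<s<1$ and $1\le r<\infty$ we use the norm
\begin{equation}\label{eq:norm}
\norm{f}_{W^{s,r}}^r=\norm{f}_{L^r(\T^3)}^r+\int_{\R^3}\norm{f(\cdot+y)-f}_{L^r(\T^3)}^r\frac{dy}{|y|^{3+sr}}.
\end{equation}
By Plancherel's theorem, $W^{s,2}=H^s$ with equivalent norms.

A \emph{state} is a pair $U=(v,S)$ consisting of a vector in $\R^3$ and a symmetric $3\times3$ matrix. Its \emph{Reynolds stress} $\RR(U)$ is the traceless part of $S-v\otimes v$. We work with distributional solutions of the linear system
\begin{equation}\label{eq:linear}
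\partial_tv+\div S=0,\qquad\div v=0.
\end{equation}
If such a solution has $\RR(U)=0$ almost everywhere, then $S=v\otimes v+p\,\Id$ for a scalar $p$, and $(v,p)$ solves \eqref{eq:Euler}.

\begin{definition}[\textbf{Walls, cells, and blocks}]
A \emph{wall} is a hyperplane $\{\nu\cdot x=ct+d\}\subset\R^4$ with $|\nu|=1$, and its \emph{speed} is $|c|$. A \emph{cell} is a nonempty bounded intersection of finitely many open half-spaces whose boundaries are walls. An \emph{$(M,\ell)$-block} is a pair $(P,U)$, where $P$ is a cell and $U=(v,S)$ is a state, such that
\begin{enumerate}[(1)]
\item $P$ is the intersection of at most $M$ half-spaces, bounded by walls of speed at most $M$;
\item $\diam P_t\le\ell$ for every $t$;
\item $|v|\le M$ and $|S|\le M^2$.
\end{enumerate}
\end{definition}

A \emph{subdivision} of a cell $P$ is a finite family of disjoint cells in $P$ which covers $P$ up to finitely many walls. Note that a wall meets every time slice in a null set. For a finite family $\FF$ of cells we put
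\[
N(\FF)=\max_{t\in\R}\#\{P\in\FF:P_t\neq\emptyset\}.
\]
Functions on $\Omega=(-\pi,\pi)^3\times\R$ are identified with their periodic extensions in $x$.

\subsection{Inductive estimates}\label{sec:estimates}

Let $K$ be the universal constant in Proposition~\ref{prop:step} below, and let $\ell_0=2\pi\sqrt3$ be the diameter of the box. Given $M_0,\Gamma_0\ge1$ and $a\ge2$, set
\begin{equation}\label{eq:parameters}
\ell_q=\ell_0\,a^{-q^3},\qquad M_q=K^qM_0,\qquad \Gamma_q=K^{q^2}M_0^{2q}\,\Gamma_0 .
\end{equation}
Then $\Gamma_{q+1}=KM_q^2\Gamma_q$, and neither $M_q$ nor $\Gamma_q$ depends on $a$.

At stage $q\ge0$ we have a solution $U_q=(v_q,S_q)$ of \eqref{eq:linear} on $\T^3\times(0,T)$, and a finite family $\BB_q$ of disjoint cells in $\Omega$, with the following properties.
\begin{enumerate}[(H1)]
\item On each $P\in\BB_q$ the field $U_q$ equals a constant $U_P$, and $(P,U_P)$ is an $(M_q,\ell_q)$-block.
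\item $\RR(U_q)=0$ almost everywhere outside the cells of $\BB_q$.
\item $N(\BB_q)\le\Gamma_q\ell_q^{-2}$.
\end{enumerate}

\subsection{Main inductive proposition}

The inductive step is performed on one block at a time.

\begin{proposition}[\textbf{Refining a block}]\label{prop:step}
There is a universal constant $K\ge1$ with the following property. Let $M\ge1$ and $0<\ell'\le\ell$, and let $(P,U)$ be an $(M,\ell)$-block, with $U=(v,S)$. Then there are a subdivision $\FF$ of $P$ and states $U_Q=(v_Q,S_Q)$, $Q\in\FF$, such that:
\begin{enumerate}[(1)]
\item each $(Q,U_Q)$ is a $(KM,\ell')$-block;
\item the field $\sum_{Q\in\FF}(U_Q-U)\mathbf 1_Q$ solves \eqref{eq:linear} on $\R^4$;
\item $|v_Q-v|\le K|\RR(U)|^{1/2}$ for every $Q\in\FF$;
\item with $\BB=\{Q\in\FF:\RR(U_Q)\ne0\}$, we have
\begin{equation}\label{eq:count}
N(\FF)\le K(\ell/\ell')^3,\qquad N(\BB)\le KM^2(\ell/\ell')^2 .
\end{equation}
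\end{enumerate}
\end{proposition}

The base case requires smallness only at the two endpoints of the time interval.

\begin{proposition}[\textbf{The base case}]\label{prop:base}
Let $u^0,u^T$ be smooth divergence-free fields on $\T^3$ with equal means, and let $\eta>0$. There are a finite family $\BB_0$ of disjoint cells in $\Omega$ and states $U_P$ such that $U_0=(v_0,S_0)=\sum_{P\in\BB_0}U_P\mathbf 1_P$ solves \eqref{eq:linear} on $\T^3\times(0,T)$, and
\begin{equation}\label{eq:base}
\norm{v_0(\cdot,t)-u^t}_{L^\infty}+\bigl\|\RR(U_0)(\cdot,t)\bigr\|_{L^\infty}\le\eta\qquad\text{for }t\in\{0,T\}.
\end{equation}
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof:main}

By Fourier truncation, choose smooth divergence-free fields $u^0,u^T$ with equal means which are within $\epsilon/2$ of $v_{\rm start},v_{\rm end}$ in $L^2$. Apply Proposition~\ref{prop:base}, with $\eta$ to be fixed at the end. Then (H1)--(H3) hold at $q=0$ for sufficiently large $M_0$ and $\Gamma_0$, which do not depend on $a$.

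\medskip\noindent\textbf{The iteration.} Given $(U_q,\BB_q)$, apply Proposition~\ref{prop:step} to each block $(P,U_P)$, $P\in\BB_q$, with $(M,\ell,\ell')=(M_q,\ell_q,\ell_{q+1})$. Denote the resulting families by $\FF(P)\supset\BB(P)$, and define
\[
U_{q+1}=U_q+\sum_{P\in\BB_q}\sum_{Q\in\FF(P)}(U_Q-U_P)\mathbf 1_Q,\qquad
\FF_{q+1}=\bigcup_{P\in\BB_q}\FF(P),\qquad \BB_{q+1}=\bigcup_{P\in\BB_q}\BB(P).
\]
The periodization of a compactly supported solution of \eqref{eq:linear} is again a solution, so $U_{q+1}$ solves \eqref{eq:linear} by item~(2). Properties (H1) and (H2) at stage $q+1$ follow from item~(1) and the definition of $\BB(P)$. Since $Q_t\ne\emptyset$ implies $P_t\ne\emptyset$ for $Q\in\FF(P)$, the bounds \eqref{eq:count} and (H3) give
\begin{equation}\label{eq:count:q}
N(\BB_{q+1})\le KM_q^2\Gamma_q\,\ell_{q+1}^{-2}=\Gamma_{q+1}\ell_{q+1}^{-2},\qquad
N(\FF_{q+1})\le K\Gamma_q\,\ell_q\,\ell_{q+1}^{-3}.
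\end{equation}
The first inequality is (H3) at stage $q+1$, which closes the induction.

\medskip\noindent\textbf{Regularity.} Fix $1\le r<\infty$ and $0<s<1/r$. By Lemma~\ref{lem:Sobolev}, the field $U_0$ and all the increments belong to $C([0,T];W^{s,r})$. Since $|U_Q-U_P|\le4M_{q+1}^2$, the same lemma and \eqref{eq:count:q} yield
\begin{equation}\label{eq:increment}
\sup_t\norm{(U_{q+1}-U_q)(\cdot,t)}_{W^{s,r}}^r\les_{s,r}M_{q+1}^{2r}\,\Gamma_q\,\ell_q\,\ell_{q+1}^{-sr}.
\end{equation}
By \eqref{eq:parameters}, the logarithm of the right side is $-(1-sr)q^3\log a+O(q^2)$ as $q\to\infty$. Hence $U_q$ converges in $C([0,T];W^{s,r})$, for every such pair $(s,r)$, to a field $U=(v,S)$.

\medskip\noindent\textbf{The equation.} In particular $U_q\to U$ in $C([0,T];L^2)$. Therefore $U$ solves \eqref{eq:linear}, and $\RR(U_q)\to\RR(U)$ in $L^1(\T^3\times(0,T))$. By (H1) and (H3), at each time the cells of $\BB_q$ occupy a volume
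\begin{equation}\label{eq:volume}
\sum_{P\in\BB_q}|P_t|\les\Gamma_q\ell_q .
\end{equation}
With (H2) this gives $\|\RR(U_q)\|_{L^1(\T^3\times(0,T))}\les TM_q^2\Gamma_q\ell_q\to0$. Thus $\RR(U)=0$, and $v$ is a weak solution of \eqref{eq:Euler}.

\medskip\noindent\textbf{The endpoints.} Let $t\in\{0,T\}$. Item~(3) of Proposition~\ref{prop:step} and \eqref{eq:base} show that $|v_1-v_0|\le K\eta^{1/2}$ at time $t$. For $q\ge1$ we use $|v_{q+1}-v_q|\le2M_{q+1}$ and \eqref{eq:volume}. Altogether,
\[
\norm{v(\cdot,t)-u^t}_{L^2}\les\eta+\eta^{1/2}+\sum_{q\ge1}M_{q+1}\Gamma_q^{1/2}a^{-q^3/2}.
\]
First choose $\eta$ small, which fixes $M_q$ and $\Gamma_q$. The series converges for $a=2$, so it tends to zero as $a\to\infty$ by dominated convergence. For small $\eta$ and large $a$ the left side is therefore at most $\epsilon/2$, and \eqref{eq:endpoints} follows. \qed

\section{Building blocks}\label{sec:blocks}

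\subsection{A second order potential}

Let $\Psi=(\phi,H)$ be a state-valued distribution. With $g=\partial_t\phi+\div H$, define
\begin{equation}\label{eq:L}
\LL\Psi=\Bigl(\Delta\phi-\nabla\div\phi,\ \ \Delta H-\nabla g-(\nabla g)^T+\div(g+\partial_t\phi)\,\Id\Bigr).
\end{equation}
This operator has constant coefficients and contains only second order derivatives in $(x,t)$. Its first component involves only $\phi$.

\begin{lemma}[\textbf{Potential}]\label{lem:potential}
For every $\Psi$, the field $\LL\Psi$ solves \eqref{eq:linear}. If $\Psi$ itself solves \eqref{eq:linear}, then $\LL\Psi=\Delta\Psi$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
The first component of \eqref{eq:L} is divergence-free. The second is symmetric, and its divergence is
\[
\Delta\div H-\Delta g+\nabla\div\partial_t\phi=-\partial_t(\Delta\phi-\nabla\div\phi).
\]
If $\Psi$ solves \eqref{eq:linear}, then $g=0$ and $\div\phi=0$, so only the Laplacians remain.
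\end{proof}

\subsection{A quadratic spline with moving interfaces}

For $1\le j\le6$ let $\zeta_j=(\xi_j,1)\in\Z^4$, where
\[
\xi_1=(0,0,0),\quad\xi_2=(1,0,0),\quad\xi_3=(0,1,0),\quad
\xi_4=(0,0,1),\quad\xi_5=(1,1,1),\quad\xi_6=(2,-1,1).
\]
The points $\xi_j$ form two nondegenerate triangles, in the planes $x_3=0$ and $x_3=1$, and no side of one is parallel to a side of the other. Thus no four of them are coplanar, which means that \emph{any four of the $\zeta_j$ are linearly independent}. Moreover, $\zeta_1,\dots,\zeta_4$ is a basis of the lattice $\Z^4$, and $\zeta_1,\zeta_2,\zeta_3$ is a basis of $\{k\in\Z^4:k_3=0\}$. Let $\Pi$ be the parallelepiped spanned by $\zeta_1,\dots,\zeta_4$.

The \emph{mesh} is the union of the hyperplanes $k+\operatorname{span}(\zeta_i,\zeta_j,\zeta_l)$, with $k\in\Z^4$ and $i<j<l$. These hyperplanes have integer normals, so they form a locally finite family. Each is a wall of speed at most $3$, because a normal $(\nu,-c)$ satisfies $c=\nu\cdot\xi_i$. The components of the complement of the mesh are called \emph{mesh cells}. Each lies in a lattice translate of $\Pi$, and there are finitely many of them modulo $\Z^4$. Consequently, a mesh cell has diameter less than $10$ and has $\les1$ faces, and a unit ball meets $\les1$ mesh cells.

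Let $\mu_j$ be the uniform probability measure on the segment $[0,\zeta_j]$, and let
\[
B=\mu_1*\dots*\mu_6=\mathbf 1_\Pi*\mu_5*\mu_6 .
\]
This is the box spline with directions $\zeta_j$. Its support $Z=\sum_j[0,\zeta_j]$ contains the origin and has diameter at most $\sum_j|\zeta_j|<10$. The properties below are standard for box splines \cite{BHR}; we include the proof.

\begin{lemma}[\textbf{Properties of the spline}]\label{lem:spline}
For scalar or vector coefficients $(c_k)_{k\in\Z^4}$, let $\Psi_c=\sum_kc_kB(\cdot-k)$.
\begin{enumerate}[(1)]
\item The second order distributional derivatives of $\Psi_c$ in $(x,t)$ are functions. They are constant on each mesh cell and have size $\les\sup_k|c_k|$.
\item If $c_k=F_{k_3}$ for a sequence $(F_n)_{n\in\Z}$, then $\Psi_c$ depends only on $x_3$, and $\partial_3^2\Psi_c=F_n-2F_{n-1}+F_{n-2}$ for $n<x_3<n+1$.
\item Let $\Psi$ be smooth, let $h>0$, and put $\Psi^h(z)=\sum_k\Psi(hk)B(z/h-k)$. Whenever $z/h$ lies in a mesh cell,
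\[
|D_z^2\Psi^h(z)-D_z^2\Psi(z)|\les h\sup_{|z'-z|\le10h}|D_z^3\Psi(z')| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:spline}]
Let $D_i$ be the derivative along $\zeta_i$. The $D_i$ span all first order derivatives, and each is a linear combination of the other five. Hence every second order derivative is a linear combination of the $D_iD_j$ with $i\ne j$, and in (1) and (3) it is enough to consider these.

For $i\neq j$, the convolution of the four measures $\mu_l$ with $l\ne i,j$ is $B_{ij}=|\Pi_{ij}|^{-1}\mathbf 1_{\Pi_{ij}}$, where $\Pi_{ij}$ is the parallelepiped spanned by the corresponding $\zeta_l$. The boundary of $k+\Pi_{ij}$ lies in the mesh, so $B_{ij}(\cdot-k)$ is constant on mesh cells. Since $\Pi_{ij}$ is a fundamental domain for a sublattice of $\Z^4$ of index $|\Pi_{ij}|$, we have $\sum_kB_{ij}(\cdot-k)=1$ on every mesh cell. Finally, $D_i\mu_i=\delta_0-\delta_{\zeta_i}$, and therefore
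\begin{equation}\label{eq:differences}
D_iD_j\Psi_c=\sum_k\bigl(c_k-c_{k-\zeta_i}-c_{k-\zeta_j}+c_{k-\zeta_i-\zeta_j}\bigr)B_{ij}(\cdot-k).
\end{equation}
This proves (1). If $c_k=\Psi(hk)$, the bracket in \eqref{eq:differences} equals
\[
h^2\int_0^1\!\!\int_0^1(D_iD_j\Psi)(hk-h\theta\zeta_i-h\theta'\zeta_j)\,d\theta\,d\theta' .
\]
Thus $D_iD_j\Psi^h(z)$ is an average of values of $D_iD_j\Psi$ on $z-hZ$, which proves (3).

For (2), the translates $k+\Pi$ with $k_3=n$ tile the slab $\{n<x_3<n+1\}$. Hence $\Psi_c=\mu_5*\mu_6*F_{\lfloor x_3\rfloor}$, which depends only on $x_3$. Both $\zeta_5$ and $\zeta_6$ have third component $1$, so
\[
\partial_3^2\Psi_c=D_5D_6\Psi_c=(\delta_0-\delta_{\zeta_5})*(\delta_0-\delta_{\zeta_6})*F_{\lfloor x_3\rfloor}.
\]
This is the stated formula.
\end{proof}

\subsection{Layered shear flows}

Let $\alpha_1,\alpha_2\ge0$ and $A=\diag(\alpha_1^2,\alpha_2^2,0)$. Let $(\sigma_n)_{n\in\Z}$ be the $4$-periodic sequence with $(\sigma_0,\dots,\sigma_3)=(1,1,-1,-1)$, and define vectors $V_n$ and states $F_n$ by
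\begin{equation}\label{eq:F}
V_n=(\alpha_1\sigma_n,\ \alpha_2\sigma_{n+1},\ 0),\qquad
F_n=\Bigl(-\tfrac12V_{n+1},\ \tfrac14(V_n\otimes V_n-A)\Bigr).
\end{equation}

\begin{lemma}[\textbf{The shear flow as a sum of splines}]\label{lem:shear}
Let $\Psi=\sum_{k\in\Z^4}F_{k_3}B(\cdot-k)$. Then
\[
\LL\Psi=(V_n,\ V_n\otimes V_n-A)\qquad\text{for }n<x_3<n+1 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:shear}]
By Lemma~\ref{lem:spline}(2), $\Psi=(\phi,H)$ depends only on $x_3$. Since $\phi\cdot e_3=0$ and $He_3=0$, it solves \eqref{eq:linear}. By Lemma~\ref{lem:potential}, $\LL\Psi=\partial_3^2\Psi=F_n-2F_{n-1}+F_{n-2}$ on the given slab. The claim now follows from the identities
\[
V_{n+1}+V_{n-1}=0,\qquad V_n\otimes V_n-A=(-1)^n\alpha_1\alpha_2\,(e_1\otimes e_2+e_2\otimes e_1). \qedhere
\]
\end{proof}

\section{Proving the main inductive estimates}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:step}}\label{sec:proof:step}

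\noindent\textbf{Normalization.} The statement is invariant under dilations of $\R^4$, which multiply $\ell$ and $\ell'$ by the same factor. It is also invariant under orthogonal changes of the space coordinates, acting on states by $(v,S)\mapsto(Ov,OSO^T)$. We may thus assume that $\ell\ge\ell'=10$ and that
\begin{equation}\label{eq:diagonal}
S-v\otimes v=p_*\Id+A,\qquad A=\diag(\alpha_1^2,\alpha_2^2,0),
\end{equation}
where $p_*$ is the smallest eigenvalue of the left side. Each $\alpha_i^2$ is a difference of two eigenvalues of $\RR(U)$, so
\begin{equation}\label{eq:alpha}
\alpha_i^2\le2|\RR(U)|\le4M^2 .
\end{equation}
Let $\Phi(x,t)=(x+tv,t)$. This map translates each time slice, and it changes the speed of a wall by at most $|v|\le M$. Therefore $P'=\Phi^{-1}(P)$ is an intersection of at most $M$ half-spaces with walls of speed at most $2M$, and $\diam P'_t\le\ell$.

\medskip\noindent\textbf{The perturbation.} With $F_n$ as in \eqref{eq:F}, define
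\begin{equation}\label{eq:perturbation}
(w,\Sigma)=\LL\Bigl(\sum_{k\,:\,k+Z\subset P'}F_{k_3}B(\cdot-k)\Bigr).
\end{equation}
This field has compact support in $P'$, and it solves \eqref{eq:linear} by Lemma~\ref{lem:potential}. By Lemma~\ref{lem:spline}(1), it takes a constant value $(w_\omega,\Sigma_\omega)$ on each mesh cell $\omega$. Since $w$ involves only the vector part of $F_n$, the same lemma and \eqref{eq:alpha} give
\begin{equation}\label{eq:size}
|w_\omega|\les|\RR(U)|^{1/2}\les M,\qquad|\Sigma_\omega|\les M^2 .
\end{equation}
Let $\FF$ be the family of nonempty sets $Q=P\cap\Phi(\omega)=\Phi(P'\cap\omega)$, where $\omega$ is a mesh cell. It is a subdivision of $P$. For such a $Q$ we set
\begin{equation}\label{eq:UQ}
v_Q=v+w_\omega,\qquad S_Q=S+\Sigma_\omega+v\otimes w_\omega+w_\omega\otimes v .
\end{equation}

\medskip\noindent\textbf{Proof of (1) and (3).} The cell $Q$ is an intersection of $\les M$ half-spaces, with walls of speed at most $M+3$, and its time slices have diameter at most $10=\ell'$. Together with \eqref{eq:size} and \eqref{eq:UQ}, this gives (1) and (3) once $K$ is large enough.

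\medskip\noindent\textbf{Proof of (2).} Almost everywhere,
\[
\sum_{Q\in\FF}(U_Q-U)\mathbf 1_Q=(w,\ \Sigma+v\otimes w+w\otimes v)\circ\Phi^{-1}.
\]
We have $\partial_t(w\circ\Phi^{-1})=(\partial_tw-v\cdot\nabla w)\circ\Phi^{-1}$. Since $v$ is constant and $\div w=0$, we also have $\div(v\otimes w+w\otimes v)=v\cdot\nabla w$. The two transport terms cancel, and (2) follows.

\medskip\noindent\textbf{Proof of (4).} Fix $t$. The set $P'_t$ is covered by $\les\ell^3$ unit balls, so $P'_t\times\{t\}$ meets $\les\ell^3$ mesh cells. This is the first bound in \eqref{eq:count}.

For the second bound, suppose that $P'\cap\omega$ contains a point $z$ at distance more than $10$ from every wall of $P'$. Then every translate $k+Z$ containing $z$ lies in $P'$. So near $z$ the sum in \eqref{eq:perturbation} agrees with the full sum over $\Z^4$, and Lemma~\ref{lem:shear} gives $\Sigma_\omega=w_\omega\otimes w_\omega-A$. By \eqref{eq:UQ} and \eqref{eq:diagonal},
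\[
S_Q-v_Q\otimes v_Q=(S-v\otimes v)+\Sigma_\omega-w_\omega\otimes w_\omega=p_*\Id ,
\]
and hence $Q\notin\BB$.

It follows that if $Q\in\BB$ and $Q_t\ne\emptyset$, then $\omega$ contains a point $(x,t)$, with $x\in P'_t$, within distance $10$ of one of the walls $\{\nu\cdot x=ct+d\}$ of $P'$. At this point
\[
|\nu\cdot x-ct-d|\le10\sqrt{1+c^2}\le30M .
\]
For our fixed $t$, these conditions confine $x$ to at most $M$ slabs of width $60M$. The part of $P'_t$ in each slab is covered by $\les M\ell^2$ unit balls. Thus there are $\les M^2\ell^2$ possible mesh cells $\omega$, which proves the second bound in \eqref{eq:count}. \qed

\subsection{Proof of Proposition~\ref{prop:base}}

\noindent\textbf{A smooth solution of the linear system.} For a smooth field $u$ on $\T^3$, let
\[
p(u)=-\Delta^{-1}\div\div(u\otimes u),\qquad J(u)=\div(u\otimes u)+\nabla p(u).
\]
The field $J(u)$ is divergence-free and has mean zero. Take a smooth function $\chi$ on $\R$ which equals $1$ near $0$ and vanishes near $T$, and set
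\[
u=\chi(t)\bigl(u^0-tJ(u^0)\bigr)+(1-\chi(t))\bigl(u^T-(t-T)J(u^T)\bigr).
\]
Then $u$ is divergence-free, its mean $\bar u$ is independent of time, and $u(\cdot,t)=u^t$ for $t\in\{0,T\}$. The field $f=\partial_tu+J(u)$ is divergence-free, has mean zero, and vanishes at $t=0$ and $t=T$. Define
\[
S=u\otimes u+p(u)\Id-\nabla\Delta^{-1}f-(\nabla\Delta^{-1}f)^T .
\]
Since $\div S=J(u)-f=-\partial_tu$, the pair $(u,S)$ is a smooth solution of \eqref{eq:linear} on $\T^3\times\R$, and
\begin{equation}\label{eq:smooth:ends}
\RR(u,S)=0\qquad\text{at }t=0\text{ and }t=T .
\end{equation}
Let $\bar S(t)$ be the spatial mean of $S$. We treat $(u-\bar u,S-\bar S)$ and $(\bar u,\bar S)$ separately.

\medskip\noindent\textbf{The part with mean zero.} The field $\Psi=\Delta^{-1}(u-\bar u,S-\bar S)$ solves \eqref{eq:linear}, so $\LL\Psi=(u-\bar u,S-\bar S)$ by Lemma~\ref{lem:potential}. Let $h>0$ be such that $2\pi/h$ is an integer, and let $\Psi^h$ be as in Lemma~\ref{lem:spline}(3). Then $\LL\Psi^h$ is $2\pi$-periodic in $x$, solves \eqref{eq:linear}, and is constant on each dilated mesh cell $h\omega$. On these cells it converges to $\LL\Psi$ as $h\to0$, uniformly for $0\le t\le T$.

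\medskip\noindent\textbf{The mean.} We pass from $\bar S(0)$ to $\bar S(T)$ across walls. For $i,j\in\{1,2,3\}$, let $\kappa=\kappa(i,j)$ be the smallest element of $\{1,2,3\}\setminus\{i,j\}$. For $(x,t)\in\Omega$ define
\[
\widetilde S_{ij}(x,t)=\begin{cases}\bar S_{ij}(0)&\text{if }t<\frac T2+\frac{T}{4\pi}x_\kappa,\\[2pt] \bar S_{ij}(T)&\text{otherwise.}\end{cases}
\]
The matrix $\widetilde S$ is symmetric, and it equals $\bar S(t)$ for $t\in\{0,T\}$. The periodic extension of $\widetilde S_{ij}$ does not depend on $x_j$. Hence $\div\widetilde S=0$, and $(\bar u,\widetilde S)$ solves \eqref{eq:linear}.

\medskip\noindent\textbf{Conclusion.} Cut $\Omega$ along the dilated mesh and along the three walls $\{t=\frac T2+\frac T{4\pi}x_\kappa\}$. Let $\BB_0$ consist of the finitely many resulting cells which meet $\{0\le t\le T\}$. They cover almost all of each time slice with $0\le t\le T$. On each $P\in\BB_0$ the solution $(\bar u,\widetilde S)+\LL\Psi^h$ of \eqref{eq:linear} is a constant, which we call $U_P$. At $t=0$ and $t=T$, the resulting field $U_0$ converges to $(u,S)$ in $L^\infty(\T^3)$ as $h\to0$. In view of \eqref{eq:smooth:ends}, the bound \eqref{eq:base} holds for small $h$. \qed

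\begin{remark}[\textbf{Compact support in time}]\label{rem:compact}
Given $E>0$, consider the cell $P=\{(x,t)\in\Omega:|t|<\frac T2+\frac T{4\pi}x_3\}$ and the field $U_0=(0,E^2e_1\otimes e_1)\mathbf 1_P$. Its periodic extension does not depend on $x_1$, so it solves \eqref{eq:linear} on $\T^3\times\R$. Run the iteration of Section~\ref{sec:proof:main} on $\T^3\times\R$, starting from $\BB_0=\{P\}$. Nothing changes outside $P$, so the limit is a weak solution with the regularity of Theorem~\ref{thm:main} which vanishes for $|t|\ge T$. By the proof of item~(4), a first generation cell containing a point farther than $\ell_1$ from $\partial P$ has $|v_Q|=E$ and is never modified again. Hence $\norm{v(\cdot,0)}_{L^2}\ge E$ when $a$ is large.
\end{remark}

\appendix

\section{A useful lemma}\label{sec:appendix}

\begin{lemma}[\textbf{Sobolev norms of piecewise constant fields}]\label{lem:Sobolev}
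Let $1\le r<\infty$ and $0<s<1/r$. Let $\FF$ be a finite family of disjoint cells in $\Omega$ whose time slices have diameter at most $\ell\le\ell_0$. If $f=\sum_{Q\in\FF}f_Q\mathbf 1_Q$ with constants $|f_Q|\le m$, then $f\in C(\R;W^{s,r}(\T^3))$ and
\[
\sup_t\norm{f(\cdot,t)}_{W^{s,r}}^r\les_{s,r}m^rN(\FF)\,\ell^{3-sr}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:Sobolev}]
Fix $t$ and $y\in\R^3\setminus\{0\}$. Each line parallel to $y$ meets the convex set $Q_t$ in an interval of length at most $\ell$, and the projection of $Q_t$ onto $y^\perp$ has area $\les\ell^2$. The symmetric difference of $Q_t$ and $Q_t-y$ therefore has volume $\les\ell^2\min(|y|,\ell)$. Periodization does not increase $L^1$ norms, and $|f|\le m$. Summing over $Q$, we obtain
\begin{equation}\label{eq:translation}
\norm{f(\cdot+y,t)-f(\cdot,t)}_{L^r}^r\le(2m)^{r-1}\norm{f(\cdot+y,t)-f(\cdot,t)}_{L^1}\les_r m^rN(\FF)\,\ell^2\min(|y|,\ell).
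\end{equation}
Because $0<sr<1$, we have $\int_{\R^3}\min(|y|,\ell)|y|^{-3-sr}dy\les_{s,r}\ell^{1-sr}$. Together with $\norm{f(\cdot,t)}_{L^r}^r\les m^rN(\FF)\ell^3$, this proves the estimate.

As $t'\to t$, the difference $g=f(\cdot,t')-f(\cdot,t)$ tends to zero at every point of the box outside finitely many planes, and hence in $L^r$. In particular, $\norm{g(\cdot+y)-g}_{L^r}\to0$ for each $y$. By \eqref{eq:translation}, dominated convergence applies to the integral in \eqref{eq:norm}, and $g\to0$ in $W^{s,r}$.
\end{proof}

\end{document}
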